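\documentclass[oneside,english,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\prob}{\mathbf{Pr}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Xx}{{\mathcal X}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\tr}{tr}
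\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rank}{rank}

\title[A Noether--Lefschetz theorem for random polynomials]{A Noether--Lefschetz theorem for random polynomials with bounded coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Draw the coefficients of a surface of degree $n$ in $\PP^3$ independently from $\{\pm1,\pm2\}$, or from $\{1,\dotsc,H\}$ with $H\ge4$ fixed. We show that, with probability tending to $1$ as $n\to\infty$, every complex curve on the surface is cut out by a single further equation.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the curves that lie in the zero set of a random polynomial with discrete coefficients. Fix a probability measure $\mu$ on $\ZZ$, let $\{\epsilon_\alpha\}$ be independent with law $\mu$, and put
\[
f(x_0,x_1,x_2,x_3)=\sum_{\alpha\in\ZZ_+^4:\,|\alpha|=n}\epsilon_\alpha x^\alpha,\qquad X=\{f=0\}\subset\PP^3_\CC .
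\]
We assume that there are an odd prime $p$ and atoms $a,b,c$ of $\mu$ with
\begin{equation}\label{eq:hyp}
a\equiv b \pmod p,\qquad a\not\equiv b\pmod{p^2},\qquad a\not\equiv c\pmod p .
\end{equation}
This holds with $p=3$ when the support of $\mu$ contains $\{-1,1,2\}$, or contains four consecutive integers. Our result is the following.

\begin{thm}\label{thm:main}
Suppose that $\mu$ satisfies \eqref{eq:hyp} and has no atom at $0$. Then
\[
\lim_{n\to\infty}\prob\big(X\textrm{ is smooth and }\Pic(X)=\ZZ\cdot\Oo_X(1)\big)=1 .
\]
If $\mu$ satisfies \eqref{eq:hyp} and has an atom at $0$, the same holds conditionally on the event that none of the four coordinate points is a singular point of $X$.
\end{thm}

Thus with high probability every curve on $X$ is the set of common roots of $f$ and one other form, and $\CC[x_0,\dotsc,x_3]/(f)$ is a unique factorization domain. In particular, in every sufficiently large degree there is a smooth surface of Picard number one whose coefficients are integers of absolute value at most $2$. As far as we know, this was open with any constant in place of $2$. The conditioning in the second statement is necessary, since each coordinate point is singular with probability $\mu(0)^4$.

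For coefficients with a density, Theorem \ref{thm:main} is the classical theorem of Noether and Lefschetz. Kozma and Zeitouni \cite{KZ} showed that another generic property survives the passage to discrete coefficients: an overdetermined Bernoulli system has no solution with high probability. Much has been learned since about irreducibility and Galois groups \cite{BK17,BK20,BV,BKK,BBK}, including Kogler's proof of the Odlyzko--Poonen conjecture \cite{Ko}. For hypersurfaces, Ono and Swaminathan \cite{OS} proved the conjecture of Browning and Sawin \cite{BS} that Bernoulli forms of large degree are smooth with high probability. Common roots and singular points are detected by one polynomial in the coefficients. By contrast, the surfaces of Picard number greater than one form a dense countable union of varieties, and it is not evident that any surface over $\QQ$ lies outside it. That some do is a theorem of Terasoma \cite{Te}, generalized by Andr\'e \cite{An} and, with $p$-adic methods, by Maulik and Poonen \cite{MP}. These results do not bound the coefficients uniformly in the degree. Explicit examples were found by Shioda in prime degree \cite{Sh} and by van Luijk in degree four \cite{vL}.

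We show that the extra line bundles on the reduction of $X$ modulo $p$ fail to lift modulo $p^2$. This obstruction was used for individual surfaces by Elsenhans and Jahnel \cite{EJ} and by Costa and Sert\"oz \cite{CS}. Its dependence on the lift is an arithmetic version of the infinitesimal method of \cite{CGGH}. Condition \eqref{eq:hyp} says that $f$ is random modulo $p$, and is still random modulo $p^2$ once its reduction is known. No two-point law has this property, so the case of $\pm1$ coefficients remains open. We also obtain no rate of convergence.

The argument is organized as follows. The reduction of $X$ is singular with probability bounded away from zero, and section \ref{sec:sing} shows that its singularities are of bounded complexity. Sections \ref{sec:ob} and \ref{sec:spec} are deterministic. They show that an extra line bundle on $X$ forces the second $p$-adic digits of the coefficients to solve a linear system, indexed by an eigenvector of Frobenius. In section \ref{sec:frob} we count points and find that each eigenspace has dimension at most $n^{1.65}$. In section \ref{sec:rank} we show that each system has about $n^{1.7}$ or more independent equations, and conclude. On a first reading one may assume that the reduction is smooth, in which case most of sections \ref{sec:ob} and \ref{sec:spec} can be skipped.

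{\it Convention}. The prime $p$ is that of \eqref{eq:hyp}, $k=\overline\FF_p$, and $W$ is the ring of Witt vectors of $k$. We write $S=k[x_0,\dotsc,x_3]$, and $z=(z_1,z_2,z_3)$ for affine or local coordinates. Positive constants $C,c$ may depend on $\mu$ and on the parameter $s$ introduced below, and their values may vary. A quantity is \emph{bounded} if it is at most such a $C$. The degree $n$ is always large compared with all bounded quantities.

\section{Singular points modulo $p$}\label{sec:sing}
Let $\kappa<1$ be the largest atom of $\mu$ modulo $p$. We use three elementary facts.
\begin{itemize}
\item[(F1)] A linear function of rank $r$ of the coefficients of $f \bmod p$ takes any given value with probability at most $\kappa^r$.
\item[(F2)] If an additive character $\chi$ of order dividing $p^K$ is nontrivial on $w$ of the monomials of $f$, then $|\EE\chi(f)|\le e^{-c_Kw}$.
\item[(F3)] In a finite quotient ring of $\ZZ[z]$, the image of the polynomials of degree $\le t$ grows strictly with $t$ until it is the whole ring.
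\end{itemize}
Call $f$ \emph{$s$-mild} if the subscheme of $\PP^3_{\ZZ_p}$ defined by $f,\partial_0f,\dotsc,\partial_3f$ has finite length at most $s$. Then $X$ is smooth, and its reduction has at most $s$ singular points.

\begin{lem}\label{lem:mild}
We have
\[
\lim_{s\to\infty}\limsup_{n\to\infty}\prob(f\textrm{ is not $s$-mild, and no coordinate point is singular on }X)=0 .
\]
\end{lem}
\begin{proof}
We sort the closed points of $\PP^3_{\FF_p}$ by degree. The first two steps are Poonen's sieve \cite{Po}, adapted to non-uniform coefficients as in \cite{OS}.

\emph{Large degree.} Work modulo $p$ in a standard affine chart. Consider the four blocks of monomials $\{z_iz^{p\alpha}\}_\alpha$, $i=1,2,3$, and $\{z^{p\alpha}\}_\alpha$. Reveal all other coefficients, and then these blocks in order. The only block that affects $\partial_if$ is the $i$th. On an irreducible variety of positive dimension some coordinate is non-constant, so its powers are linearly independent. By (F1), $\partial_if$ vanishes on any given such variety with probability at most $\kappa^{n/p-1}$. Apply this to the components of $\{\partial_1f=\dotsb=\partial_{i-1}f=0\}$ for $i=1,2,3$. By Bezout's theorem, with probability $1-o(1)$ there are at most $n^3$ critical points. By (F1) and (F3), the last block makes $f$ vanish at a given one of degree $j$ with probability at most $\kappa^{\min(j,n/p)}$. So with probability $1-o(1)$ no singular point has degree above $C\log n$.

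\emph{Medium degree.} Let $x$ have degree $j\le C\log n$ and not be a coordinate point. In a suitable chart $z_1(x)\ne0$. The ring $\FF_p[z]/\fm_x^2$ is spanned by the monomials of degree $\le4j$, and also by their translates by any fixed power of $z_1$. Hence a nontrivial character of this ring is nontrivial on $cn/\log n$ monomials. By (F2), $x$ is singular with probability at most $p^{-4j}+e^{-cn/\log n}$. There are at most $Cp^{3j}$ such points, so the degrees $j_0<j\le C\log n$ contribute $Cp^{-j_0}+o(1)$.

\emph{A fixed point.} It remains to show that the length at a fixed $x$ is tight. The completed local ring of $\PP^3_{\ZZ_p}$ at $x$ is $W(\FF_q)[[z]]$. If $x$ is not a coordinate point, the last argument applied to $\ZZ[z]/\fm_x^K$ shows that the germ of $f$ converges in law to Haar measure. At a coordinate point it converges to a series with independent coefficients of law $\mu$. In both cases the limit $F$ has i.i.d.\ coefficients that are non-constant modulo $p$. The condition that $(F,\nabla F)$ has colength $\le s$ depends only on $F\bmod\fm_x^{s+2}$. So it suffices to show that almost surely the colength is finite, unless $F(0)=\nabla F(0)=0$. This exception has probability zero in the Haar case, and is excluded in the statement in the other case.

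If $\mathfrak p$ is a non-maximal prime of $\FF_q[[z]]$, then $\FF_q[[z_l]]\cap\mathfrak p=0$ for some $l$. Thus, given the other blocks, $\partial_iF\in\mathfrak p$ has probability zero. Revealing the blocks as before, we see that $(p,\nabla F)$ has finite colength almost surely. If $(F,\nabla F)$ still has infinite colength, then $F$ has a singular point $w$ in the open unit polydisc over a finite extension $\KK$ of $\QQ_p$. By symmetry we need only exclude $w_1\neq0$.

In characteristic zero, a germ vanishing at $w$ is integral over the product of $\fm_w$ and its Jacobian ideal \cite[\S7.1]{HS}. Hence $|F(z)|\le C_F|z-w|\,|\nabla F(z)|$ near $w$. So, for one of countably many compact balls $B\subset\KK^3\setminus\{z_1=0\}$ in the polydisc, $F$ belongs to the closed set
\[
A_B=\{F:\ F\textrm{ has a singular point in }B,\textrm{ and }|F|\le|pz_1|\,|\nabla F|\textrm{ on }B\}.
\]
The series $F$ and $F+tz_1^j$ with $t\ne0$ cannot both lie in $A_B$. Indeed, at a singular point of the second we would have $F\ne0$ and $|z_1||\nabla F|\le|F|$. Now let $F_j$ be $F$ with the coefficient of $z_1^j$ resampled. Approximating $A_B$ by cylinder sets, as $j\to\infty$ we get $\prob(F\in A_B,F_j\notin A_B)\to0$, while $\prob(F\in A_B,F_j\ne F)$ tends to a positive multiple of $\prob(A_B)$. Therefore $\prob(A_B)=0$.
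\end{proof}

\section{The obstruction modulo $p^2$}\label{sec:ob}
In this section and the next, $f$ is a fixed $s$-mild form. Let $\Xx\subset\PP^3_W$ be its zero scheme, $\Xx_r$ the reduction modulo $p^r$, and $Y=\Xx_1$. Then $Y$ is an integral normal surface. We write $\Sigma$ for its singular set, and a superscript $\circ$ means that $\Sigma$ has been removed. So $\Cl(Y)=\Pic(Y^\circ)$. Let $h$ be the hyperplane class, and $\Omega_\PP$ the restriction of $\Omega^1_{\PP^3}$ to $Y$.

Each $x\in\Sigma$ is defined over $\FF_{p^{s!}}$, and $\fm_x^s\subset(f,\nabla f)$ in the ring $W(\FF_{p^{s!}})[[z]]$. A perturbation of $f$ by an element of $\fm_x^{2s+1}$ is therefore, up to a unit, of the form $f+\sum c_{ij}\partial_if\partial_jf$ with $c_{ij}\in\fm_x$. By Hensel's lemma this equals $f$ composed with a substitution $z_i\mapsto z_i+\sum_jy_{ij}\partial_jf$, $y_{ij}\in\fm_x$. This is the usual finite determinacy. It shows that, given $s$, \emph{there are finitely many possible completed local rings $\widehat\Oo_{\Xx,x}$}, together with their structure over $W(\FF_{p^{s!}})$. Their invariants are thus bounded.

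We say that a local cohomology class at $x$ has \emph{order} $\le K$ if $\fm_x^K$ kills it. Let $\Ee$ be a vector bundle on $Y$ whose dual is globally generated. There is an exact sequence
\begin{equation}\label{eq:loc}
0\to H^1(Y,\Ee)\to H^1(Y^\circ,\Ee)\to\bigoplus_{x\in\Sigma}H^2_x(\Ee)\to H^2(Y,\Ee).
\end{equation}
Write $\Loc_K\subset H^2(Y,\Ee)$ for the image of the classes of order $\le K$. If $K$ is bounded, then $H^0(\Ee^\vee(n-4))$ surjects onto $\bigoplus_x\Ee^\vee(n-4)/\fm_x^K$. Since $\omega_Y=\Oo(n-4)$, Serre duality and local duality give the following.
\begin{itemize}
\item[(L1)] The last map in \eqref{eq:loc} is injective on classes of bounded order. So a class in $H^1(Y^\circ,\Ee)$ whose local components have bounded order comes from $H^1(Y,\Ee)$.
\item[(L2)] $\Loc_K$ is the annihilator of the sections of $\Ee^\vee(n-4)$ that vanish to order $K$ on $\Sigma$.
\end{itemize}
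Recall also that $H^1(Y,\Oo(t))=0$ for all $t$. By the Euler sequence, $H^0(Y,\Omega_\PP)=0$, and $H^1(Y,\Omega_\PP)$ is the line spanned by $c_1(h)$.

\begin{lem}\label{lem:basic}
We have $H^0(Y^\circ,\Omega^1_Y)=0$, and $c_1(h)\ne0$ in $H^1(Y^\circ,\Omega^1_Y)$. The minimal resolution $\widetilde Y$ has trivial Albanese variety. The $\ZZ_{(p)}$-module
\[
\Pi=(\Cl(Y)/\ZZ h)\otimes\ZZ_{(p)}
\]
is free of finite rank.
\end{lem}
\begin{proof}
On $Y^\circ$ we have the sequence $0\to\Oo(-n)\xrightarrow{df}\Omega_\PP\to\Omega_Y^1\to0$. Suppose that $\lambda\in H^1(Y^\circ,\Oo(-n))$ maps into $H^1(Y,\Omega_\PP)$. Its local components are killed by $\nabla f$, so they have order $\le s$, and $\lambda=0$ by (L1). This proves the first two claims. One-forms on the Albanese variety inject into those on $\widetilde Y$ \cite{Ig}, which proves the third. Hence $\Pic(\widetilde Y)$ and its quotient $\Cl(Y)$ are finitely generated.

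Finally, if $pM=jh$, then taking $c_1$ gives $p\mid j$. So it is enough to show that $pM=0$ implies $M=0$. If $u_{ij}^p=g_i/g_j$, the forms $\dlog g_i$ glue and therefore vanish. Then the $g_i$ are $p$th powers, and $(u_{ij})$ is a coboundary.
\end{proof}

We shall lift line bundles from $Y^\circ$ to two kinds of thickenings: $\Xx_r$ with $r$ bounded, and the scheme $Z\subset\PP^3_W$ defined by $(p,f)^2$. Let $\fn$ be the ideal of $Y$ in the thickening. Since $p$ is odd, $\exp:\fn\to1+\fn$ is an isomorphism, and the series for $\exp$ and $\log$ have boundedly many terms.

We first do this near a point $x\in\Sigma$. Let $A=\Oo_{Y,x}$, let $B$ be the local ring of the thickening, and let $U_A,U_B$ be their punctured spectra. Both $B$ and $\fn$ are filtered by free $A$-modules, so they are Cohen--Macaulay, and $\Gamma(U_B,\Oo)=B$. Two lifts to $U_B$ of a line bundle on $U_A$ differ by $\exp\lambda$ for a unique $\lambda\in H^1(U_B,\fn)=H^2_x(\fn)$. For a line bundle $L$ on $U_B$, let $\tr(L)\subset B$ be the ideal generated by the products $ee^*$ of a section of $L$ and a section of $L^{-1}$. We say that $L$ has \emph{order} $\le K$ if $\fm_x^K\subset\tr(L)$. Order is unchanged by inversion and subadditive under tensor product, and it does not increase on restriction to a smaller thickening.

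\begin{lem}\label{lem:order}
Every line bundle on $U_A$ has a lift of bounded order. A class $\lambda\in H_x^2(\fn)$ has bounded order if and only if the line bundle $\exp\lambda$ does.
\end{lem}
\begin{proof}
Suppose that $(a_1,a_2)\subset B$ has bounded colength, and that $L$ is glued from trivial bundles on $\{a_1\neq0\}$ and $\{a_2\ne0\}$ by a unit $u$ with $u^{\pm1}\in(a_1a_2)^{-j}B$. Then $a_i^j$ times the $i$th frame is a global section, and likewise for $L^{-1}$. So $a_i^{2j}\in\tr(L)$, and $L$ has bounded order if $j$ is bounded. We use this remark twice.

Let $M$ be a nontrivial line bundle on $U_A$. Its module of sections is maximal Cohen--Macaulay of rank one. So it is the cokernel of a square matrix over $\Oo_{\PP^3_k,x}$ with determinant $f$. The entries of the adjugate matrix lie in $\tr(M)$. Differentiating the determinant gives $\partial_if\in\tr(M)$, so $\fm_x^s\subset\tr(M)$. The multiplicity of $A$ is at most $s+1$, so the ideal $\tr(M)$ has bounded multiplicity.

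Choose general $k$-linear combinations $e_1,e_2$ of generators of the sections of $M$, and similarly $e_1^*,e_2^*$ for $M^{-1}$. Put $a_i=e_ie_i^*$. Take a modification of $\operatorname{Spec}A$ over $x$ on which both modules generate invertible sheaves. Its closed fibre has dimension at most one, so $a_1,a_2$ generate the pullback of $\tr(M)$. Thus the colength of $(a_1,a_2)$ is the multiplicity of $\tr(M)$. The transition function of $M$ is $b_1/a_2$, where $b_1=e_1e_2^*$, $b_2=e_2e_1^*$ and $b_1b_2=a_1a_2$. Lift these four elements to $B$. The last relation then holds up to an element of $\fn$, so the remark applies to $u=b_1/a_2$. This proves the first claim.

If $\lambda$ has bounded order, it is killed by a system of parameters $a_1,a_2$ of bounded colength. Then $\lambda$ is represented by an element of $(a_1a_2)^{-1}\fn$, and the remark applies to $\exp\lambda$.

Conversely, let $e,e^*$ be sections of $\exp(\pm\lambda)$. On an affine cover, $e$ is given by functions $a+\nu_i$, with $a\in B$ and $\nu_i$ a section of $\fn$. If $a\notin\fn$, then $a$ is not a zero divisor, and
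\[
\lambda_{ij}=\log(1+\nu_i/a)-\log(1+\nu_j/a).
\]
So a bounded power of $a$ kills $\lambda$. This is also true if $a\in\fn$. Since $ee^*\in aB+\fn$, a bounded power of $ee^*$ kills $\lambda$. If $\exp\lambda$ has bounded order, boundedly many such products generate $\tr(\exp\lambda)$, so $\lambda$ has bounded order.
\end{proof}

Now take $M\in\Cl(Y)$ and a local lift $L_x$ at each $x\in\Sigma$. Cover $Y$ by affine sets $V_i$ so that each $x\in\Sigma$ lies in only one. On each $V_i^\circ$ there is, up to isomorphism, a unique lift of $M$ with the prescribed germs. Identify these lifts on the overlaps, which are affine. The failure of the cocycle condition is a class
\[
\ob(M;L_x)\in H^2(Y,\fn).
\]
It is additive and compatible with restriction of the thickening. It vanishes if and only if $M$ has a global lift with the germs $L_x$. Twisting $L_x$ by $\exp\lambda_x$ changes it, up to sign, by the image of $(\lambda_x)$.

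Write $f=f_0+pg$, where $f_0$ has coefficients in $\{0,\dotsc,p-1\}$. The scheme $Z$ depends only on $f_0$, and its ideal is $\fn=\Oo_Y\cdot p\oplus\Oo_Y(-n)\cdot f_0$. So for $Z$ we may write
\[
\ob(M;L_x)=(\eta,\xi)\in\mathbf H:=H^2(Y,\Oo)\oplus H^2(Y,\Oo(-n)).
\]
On $\Xx_2\subset Z$ we have $f_0=-pg$. Hence
\begin{equation}\label{eq:linear}
\textrm{the obstruction for }\Xx_2\textrm{ is }\ \eta-g\xi\in H^2(Y,\Oo).
\end{equation}
We always use the lifts provided by Lemma \ref{lem:order}. By that lemma, if $K$ is bounded and large enough, then $(\eta,\xi)$ modulo $\Loc_K$ is independent of the choices and additive in $M$. We obtain a linear map
\[
\ob:\Pi/p\Pi\to\mathbf H/\Loc_K
\]
which depends only on $f\bmod p$.

\begin{lem}\label{lem:inj}
For every large enough bounded $K$, this map is injective. Moreover, $\partial_if\cdot\xi\in\Loc_K$ for all $M$ and $i$.
\end{lem}
\begin{proof}
The restriction of $\Omega^1_{Z/W}$ to $Y$ is $\Omega_\PP$, so $L_x$ has a Chern class in $H^2_x(\Omega_\PP)$. It is killed by every product $ee^*$, because the frame $e$ defines a connection whose poles are cleared by $ee^*$. So it has bounded order. Applying $\dlog$ to the construction of $\ob$, we see that $\xi\,df\in H^2(Y,\Omega_\PP)$ is, up to sign, the image of these local classes. Composing with $\Omega_\PP\to\Oo(-1)^4$ proves the second claim.

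For the first, suppose $(\eta,\xi)\in\Loc_K$. After twisting the $L_x$, we find that $M$ lifts to $Z^\circ$ with germs of bounded order. By (L1), the Chern class of this lift lies in $H^1(Y,\Omega_\PP)$. Thus $c_1(M)=t\,c_1(h)$ in $H^1(Y^\circ,\Omega_Y^1)$ for some $t\in k$. We now use the construction of Deligne and Illusie \cite{DI}, keeping track of the poles at $\Sigma$.

Take a fine affine cover of the smooth scheme $\Xx_2^\circ$, with lifts $\phi_i$ of the absolute Frobenius. Let $u_{ij}$ and $v_{ij}$ be the transition functions on $\Xx_2^\circ$ of the lift of $M$ and of $\Oo(1)$. On $Y^\circ$ there are one-forms $\beta_i$ with
\[
\dlog u_{ij}-t\dlog v_{ij}=\beta_i-\beta_j .
\]
The operator $\zeta_i=\phi_i^*/p$ is $p$-linear and sends one-forms on $Y^\circ$ to closed ones. Define a $p$-linear map $\delta_{ij}:\Omega^1\to\Oo$ by $\delta_{ij}(dy)=(\phi_iy-\phi_jy)/p$. For a unit $u$, define $w_i(u)$ by $\phi_iu=u^p(1+pw_i(u))$. Then $w_i$ takes products to sums, and
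\[
\zeta_i-\zeta_j=d\circ\delta_{ij},\qquad\zeta_i\dlog u=\dlog u+dw_i(u),\qquad w_i(u)-w_j(u)=\delta_{ij}\dlog u .
\]
The last identity shows that
\[
c_{ij}=w_i(u_{ij})-t^pw_i(v_{ij})+\delta_{ij}(\beta_j)
\]
is a cocycle. The first two give
\begin{equation}\label{eq:DI}
\zeta_i\beta_i-\zeta_j\beta_j=\dlog u_{ij}-t^p\dlog v_{ij}+dc_{ij}.
\end{equation}

We claim that $[c]\in H^1(Y^\circ,\Oo)$ has local components of bounded order. Near $x\in\Sigma$, take sections $e,e^*$ of the lift and of its inverse, and an index $l$. Add to the cover the set $V_*=\{ee^*\partial_lf\ne0\}$. On it use the frame $e$, a frame of $\Oo(1)$ at $x$, and the lift $\phi_*$ with $\phi_*z_i=z_i^p$ for $i\ne l$. Solving the equation of $\Xx_2$ for $\phi_*z_l$ introduces only the denominator $(\partial_lf)^p$. The function $u_{*j}$ is regular on the $j$th set and divides $ee^*$. So $(ee^*\partial_lf)^pc_{*j}$ is regular on the $j$th set, near $x$. Since $c_{ij}=c_{*j}-c_{*i}$, the element $(ee^*\partial_lf)^p$ kills the local component. This proves the claim.

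By (L1), $[c]=0$. So by \eqref{eq:DI}, $\dlog u_{ij}-t^p\dlog v_{ij}$ is the coboundary of closed forms $\beta_i'$. In particular $(t-t^p)c_1(h)=0$, and $t\in\FF_p$ by Lemma \ref{lem:basic}. After subtracting a multiple of $h$ from $M$ we have $\dlog u_{ij}=\beta_i'-\beta_j'$. The Cartier operator $\mathsf C$ fixes logarithmic forms, so the forms $(1-\mathsf C)\beta_i'$ glue. They vanish by Lemma \ref{lem:basic}. By Cartier's theorem, $\beta_i'=\dlog g_i$ after refining the cover. The cocycle $u_{ij}g_j/g_i$ on $Y^\circ$ has zero differential, so it is the $p$th power of a cocycle. Hence $M\in p\Cl(Y)$.
\end{proof}

\section{Specializing line bundles}\label{sec:spec}
The Frobenius automorphism $\sigma$ of $k$ acts on $\Pi$ with finite order. Let $\Pi_m$ be the kernel of $\Phi_m(\sigma)$, where $\Phi_m$ is the $m$th cyclotomic polynomial. It is saturated in $\Pi$. It is also a free module over the principal ideal domain $\ZZ_{(p)}[t]/\Phi_m$, and we call its rank $\rho_m$. Each eigenspace of $\sigma$ on $\Pi_m\otimes k$, where $\sigma$ acts $k$-linearly, has dimension $\rho_m$.

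\begin{lem}\label{lem:spec}
Let $K$ be bounded and large enough, and suppose $\Pic(X)\ne\ZZ h$. Then for some $m$ there is a nonzero $\sigma$-stable subspace of $\Pi_m/p\Pi_m$ on which $\eta-g\xi\equiv0\pmod{\Loc_K}$.
\end{lem}

We need the standard description of the class group of a complete normal surface singularity over a finite field (see \cite{Ar,Li}). It is the Picard group of a resolution modulo the exceptional curves. The bundles of degree zero on all these curves form a subgroup of finite index. This subgroup is $G(k)$, where the connected commutative algebraic group $G$ is $\Pic^0$ of a sufficiently thick exceptional divisor. Multiplying $G$ by a high power of $p$ gives a semi-abelian variety. Hence $\mathcal G=\bigoplus_{x\in\Sigma}\Cl(\widehat\Oo_{Y,x})$ has the following properties.
\begin{itemize}
\item[(G1)] It is a torsion group.
\item[(G2)] For bounded $j\ge1$, the subgroup fixed by $\sigma^{j}$ has bounded size.
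\item[(G3)] There are bounded $b_0,d_0$ such that each finite $p$-subgroup of $p^{b_0}\mathcal G$ is generated by $d_0$ elements.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
\emph{Step 1: a local module of finite rank.} Put $\widehat H_x=\varprojlim H^2_x(\Oo_{\Xx_r})$. This $W$-module is torsion free, with reduction $H^2_x(\Oo_Y)$. Let $\Lambda_x\subset\widehat H_x$ be the submodule killed by all continuous $W$-derivations of $\widehat\Oo_{\Xx,x}$. It is saturated, and we claim that it is finitely generated.

By finite determinacy we may define the germ by a polynomial $F\in W[z]$. Adding a suitable high power of $p$, we may assume that the affine surface $F=0$ is smooth in characteristic zero. Identify $H^2_x(\Oo_{\Xx_r})$ with the kernel of $F$ on $H^3_x((W/p^r)[[z]])$. The residue pairing then embeds $\widehat H_x$ in the $W$-dual of $W[z]/(F)$. The derivations $\theta_{ij}=\partial_iF\,\partial_j-\partial_jF\,\partial_i$ kill $F$ and have zero divergence, so they are skew-adjoint for this pairing. Thus $\Lambda_x$ annihilates their images. After inverting $p$, the quotient of $W[z]/(F)$ by these images is $\Omega^2/d\Omega^1$ of the smooth affine surface. This is its second de Rham cohomology, which has finite dimension. So $\Lambda_x$ embeds in a finite power of $W$, as claimed.

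It follows that the image of $\Lambda=\bigoplus_x\Lambda_x$ modulo any bounded power of $p$ has bounded order. By (L1), the map $\Lambda\to H^2(\Xx,\Oo)$ is injective modulo $p$. Therefore
\begin{equation}\label{eq:split}
\Lambda\textrm{ embeds in }H^2(\Xx,\Oo)\textrm{ as a direct summand.}
\end{equation}

\emph{Step 2: specialization.} Since $H^1(X,\Oo)=0$, the group $\Pic(X)$ is the same over all algebraically closed fields of characteristic zero. A line bundle $L$ on $X$ is thus defined over a finite extension of $W[1/p]$, with ring of integers $R$, say. It extends uniquely to the regular scheme $\Xx_R^\circ$. Restriction to $Y^\circ$ defines a homomorphism $\spe:\Pic(X)\to\Cl(Y)$, and its image is $\sigma$-stable.

By (G1), after replacing $L$ by a power, $M=\spe(L)$ lies in $\Pic(Y)$. The reduction of $\Xx_R$ modulo $p$ is $Y\otimes_kR/p$, and a large $p$-power kills the nilpotent parts of the transition functions. So, after taking a further power, $L\bmod p$ is the constant extension of $M$. Near $x\in\Sigma$ the reductions $L\bmod p^r$ are then given by $\exp(p\lambda_x)$, for a unique $\lambda_x\in\widehat H_x\otimes R$.

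Let $\theta$ be a derivation as in Step 1, and $u_{ij}$ the transition functions of $L$. The cocycle $\theta u_{ij}/u_{ij}$ defines a class in $H^1(\Oo)$ of the punctured spectrum of $\widehat\Oo_{\Xx,x}\otimes R$. This group vanishes, because the ring has depth three. The image of the class in $\widehat H_x\otimes R$ is $p\,\theta\lambda_x$. Hence $\lambda_x\in\Lambda_x\otimes R$.

For $M\in\Pic(Y)$, let $o(M)\in H^2(\Xx,\Oo)$ be the limit of the obstructions for the $\Xx_r$, taken with trivial local lifts and with $p\Oo$ identified with $\Oo$. This is a homomorphism. The same construction can be made over $R$, and there $L$ is a global lift. So
\begin{equation}\label{eq:oM}
o(M)=\pm\sum_x\lambda_x\quad\textrm{in }H^2(\Xx,\Oo)\otimes R.
\end{equation}
Let $\Uu\subset\Cl(Y)$ consist of the classes with a nonzero multiple in the image of $\spe$. From \eqref{eq:split} and \eqref{eq:oM} we get
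\begin{equation}\label{eq:inLambda}
o(M)\in\Lambda\qquad\textrm{for all }M\in\Uu\cap\Pic(Y).
\end{equation}

\emph{Step 3: the kernel of $\spe$ is torsion.} Suppose $M=0$ in Step 2. Then all $\lambda_x$ vanish, by \eqref{eq:split} and \eqref{eq:oM}. As $H^1(\Xx_r,\Oo)=0$, each reduction $L\bmod p^r$ is trivial on the complement of $\Sigma$. Global functions are constant, so the trivializations can be chosen compatibly. There is an exact sequence
\[
H^0(\Xx_R^\circ,L)^\wedge\to\varprojlim H^0(\Xx_R^\circ,L/p^r)\to\varprojlim H^1(\Xx_R^\circ,L)[p^r],
\]
where the hat is $p$-adic completion. Let $\mathcal L$ be the reflexive extension of $L$ to $\Xx_R$. The module $H_x^2(\mathcal L)$ is dual to $\operatorname{Ext}^1(\mathcal L_x,\Oo_x)$, which has finite length. So $H^1(\Xx_R^\circ,L)$ is finitely generated over $R$, and the last term of the sequence vanishes. Hence $L$ has a nonzero section. So does $L^{-1}$, and $L$ is trivial on $X$.

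By the Lefschetz hyperplane theorem, $\Pic(X)/\ZZ h$ is torsion free. So under our hypothesis the saturated $\sigma$-stable submodule of $\Pi$ spanned by $\Uu$ is nonzero. Choose $m$ so that its intersection $\Uu_m$ with $\Pi_m$ is nonzero.

\emph{Step 4: bounding the local indices.} Let $\gamma:\Pi\to\mathcal G\otimes\ZZ_{(p)}$ be the localization map. We claim that, for some bounded $b$, the module $\Uu'=\Uu_m\cap\ker(p^b\gamma)$ is not contained in $p\Uu_m$. If $\rank\Uu_m>d_0$, take $b=b_0$. By (G3), $\Uu_m/\Uu'$ is generated by $d_0$ elements, so it cannot surject onto $\Uu_m/p\Uu_m$. If $\rank\Uu_m\le d_0$, then $\deg\Phi_m\le d_0$, so $m$ is bounded. By (G2), $\gamma(\Uu_m)$ has bounded size, and we can arrange $\Uu'=\Uu_m$. In both cases the image of $\Uu'$ in $\Pi_m/p\Pi_m$ is nonzero and $\sigma$-stable. This is the subspace we want.

\emph{Step 5: dividing by $p^b$.} Each element of this subspace is represented by some $M\in\Uu$ with $p^bM\in\Pic(Y)$. Choose local lifts $L_x$ of $M$ to $\Xx_{b+2}$ of bounded order, and let $\vartheta\in H^2(\Oo_{\Xx_{b+1}})$ be the obstruction. By Lemma \ref{lem:order}, the $p^b$th power of $L_x$ differs from the trivial lift by a class of bounded order. Together with \eqref{eq:inLambda}, this shows that $p^b\vartheta$ is the image of local classes of some bounded order $K'$.

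So if $Q$ is a section of $\Oo_\Xx(n-4)$ lying in $\fm_x^{K'}$ for all $x\in\Sigma$, then $p^bQ\vartheta=0$ in $H^2(\Oo_{\Xx_{b+1}}(n-4))=W/p^{b+1}$. That is, $Q\vartheta\equiv0\pmod p$. Every section of $\Oo_Y(n-4)$ that vanishes to order $K'$ on $\Sigma$ lifts to such a $Q$, since $H^0(\Oo_\Xx(n-4))$ surjects onto $\bigoplus_x\Oo_{\Xx,x}/\fm_x^{K'}$. By (L2), $\vartheta\bmod p$ lies in $\Loc_{K'}$. But $\vartheta\bmod p$ is an obstruction for $\Xx_2$ computed with local lifts of bounded order. By \eqref{eq:linear} and Lemma \ref{lem:order}, it agrees with $\eta-g\xi$ modulo $\Loc_K$.
\end{proof}

From now on $K$ is a fixed bounded integer for which Lemmas \ref{lem:inj} and \ref{lem:spec} hold.

\section{Eigenvalues of Frobenius}\label{sec:frob}
We return to random $f$. We do not need a good bound on the rank of $\Pi$, only on the multiplicity of each eigenvalue.

\begin{lem}\label{lem:mult}
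If $f$ is $s$-mild then $\rank\Pi\le Cn^3$. The probability that $f$ is $s$-mild and $\max_m\rho_m>n^{1.65}$ tends to $0$.
\end{lem}
\begin{proof}
Put $\ell=\lfloor n^{1.4}\rfloor$ and $t=\lfloor n/10\rfloor$. We first show that
\begin{equation}\label{eq:count}
\EE\Big[\big|\#Y(\FF_{p^j})-p^{2j}\big|\,\mathbf 1_{f\textrm{ is $s$-mild}}\Big]\le Cnp^j,\qquad1\le j\le\ell .
\end{equation}
The coordinate planes meet $Y$ in curves of degree $n$, which contribute at most $Cnp^j$. Call a closed point $x$ of the torus, of degree at most $\ell$, \emph{good} if the polynomials of degree $\le t$ surject onto its residue field $\FF_p(x)$. Otherwise call it \emph{bad}.

To count bad points we use the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}. It states that nonzero subspaces $A,B$ of a finite separable field extension satisfy $\dim AB\ge\dim A+\dim B-\dim\KK$, where $\KK$ is the subfield stabilizing $AB$. Let $x$ be bad of degree $j$, and put $D=\lceil101n^{0.4}\rceil$ and $q=\lfloor t/D\rfloor$. Let $A\subset\FF_p(x)$ be the image of the polynomials of degree $\le D$. The stabilizer $\KK$ of $A^q$ is a proper subfield. Since $A$ contains $1$ and generates $\FF_p(x)$, we have $\dim A\KK\ge2\dim\KK$. Applying the theorem to the successive powers of $A\KK$ gives
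\[
j>\dim A^q\ge q(\dim A\KK-\dim\KK)\ge\tfrac q2\dim A .
\]
Hence $\dim A<D^2/2$, so every pair of coordinates of $x$ satisfies a nonzero equation of degree $\le D$ over $\FF_p$. There are at most $e^{CD^2}$ choices for these three equations. Each choice defines a set of dimension $\le1$ and degree $\le D^3$. So there are at most $e^{Cn^{0.8}}p^j$ bad points of degree $j$. By (F3) and (F1), a bad point has $j>t$ and lies on $Y$ with probability at most $\kappa^t$. Thus bad points are negligible in \eqref{eq:count}, and there are $p^{3j}+O(p^{2j})$ good geometric points of degree $j$.

Let $x\ne y$ be good. The ideal of each is generated in degree $\le t+1$, so the polynomials of degree $\le2t+1$ surject onto $\FF_p(x)\times\FF_p(y)$. Choose a basis of this ring consisting of at most $2\ell$ such monomials. Its translate by any monomial of degree $\le n/2$ is again a basis, and each monomial lies in at most $2\ell$ translates. So a nontrivial character of the ring is nontrivial on at least $cn^3/\ell$ monomials. By (F2), the probabilities for the pair $(f(x),f(y))$ differ from uniform by at most $e^{-cn^{1.6}}$. This is negligible even when summed over all pairs. The number of good $\FF_{p^j}$-points on $Y$ therefore has mean $p^{2j}+O(p^j)$ and variance at most $Cjp^{2j}$. This proves \eqref{eq:count}.

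Now let $f$ be $s$-mild. Since the singularities are bounded, $\#\widetilde Y(\FF_{p^j})$ differs from $\#Y(\FF_{p^j})$ by at most $Cp^j$. Also $\chi(\Oo_{\widetilde Y})$ and $K_{\widetilde Y}^2$ differ by bounded amounts from their values for a smooth surface of degree $n$. By Lemma \ref{lem:basic} the odd Betti numbers of $\widetilde Y$ vanish, so Noether's formula gives $b_2\le Cn^3$. Let $p\omega_1,\dotsc,p\omega_{b_2}$ be the eigenvalues of Frobenius on the second \'etale cohomology of $\widetilde Y$. By Deligne's theorem \cite{De}, $|\omega_i|=1$. With $t_j=\sum_i\omega_i^j$ we have
\[
\#\widetilde Y(\FF_{p^j})=1+p^jt_j+p^{2j}.
\]
The module $\Pi\otimes\QQ$ is a quotient of $\operatorname{NS}(\widetilde Y)\otimes\QQ$. Hence $\rank\Pi\le b_2$, and a primitive $m$th root of unity $\zeta$ occurs at least $\rho_m$ times among the $\omega_i$. Therefore
\[
\rho_m\le\frac1{\ell^2}\sum_i\Big|\sum_{j=0}^{\ell-1}(\omega_i/\zeta)^j\Big|^2\le\frac{b_2}\ell+\frac2\ell\sum_{j=1}^{\ell}|t_j| .
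\]
The right side does not depend on $m$. By \eqref{eq:count}, its expectation on the mild event is at most $Cn^{1.6}$. Markov's inequality finishes the proof.
\end{proof}

\section{Rank analysis and proof of Theorem \ref{thm:main}}\label{sec:rank}
We shall twice need a union bound over a family of linear systems with parameters in the infinite field $k$. Bezout's theorem provides one.

\begin{lem}\label{lem:param}
Let $v\in k^N$ have independent coordinates, all of whose atoms are at most $\kappa'<1$. Let $A(t)$ be a matrix and $b(t)$ a vector, with entries that are polynomials of degree $\le\Delta$ in $t\in k^\nu$. Then for integers $r\ge\nu$,
\[
\prob\big(\exists t:\ \rank A(t)\ge r,\ A(t)v=b(t)\big)\le(\nu+1)(1+r\Delta)^\nu(\kappa')^{r-\nu}.
\]
\end{lem}
\begin{proof}
An irreducible variety of codimension $j$ and degree $d$ contains $v$ with probability at most $d(\kappa')^j$. This follows by induction on $N$: either the first coordinate is constant on the variety, or each slice has codimension $j$ and total degree at most $d$.

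Take $r$ general linear combinations of the equations. They have rank $r$ at the generic point of each component of any given subvariety of $\{\rank A(t)\ge r\}$. So $\nu+1$ such choices cover all the relevant $t$. At the cost of a factor $\nu+1$, we may therefore assume that there are exactly $r$ equations.

The solutions $(t,v)$ with $\rank A(t)=r$ then form an irreducible variety of codimension $r$. Let $H_1,H_2$ be the hyperplane classes of $\PP^\nu\times\PP^N$. Imposing the equations one at a time shows that the class of its closure is coefficientwise at most $(\Delta H_1+H_2)^r$. Its image in $\PP^N$ has codimension at least $r-\nu$. The degree of the image is at most one of these coefficients, hence at most $(1+r\Delta)^\nu$.
\end{proof}

By Serre duality, $\xi\in H^2(Y,\Oo(-n))$ is a linear functional on $S_{2n-4}$ that kills the multiples of $f$. Forms act on functionals by $(B\xi)(A)=\xi(AB)$. Put $u=\lceil\log^2n\rceil$. The next lemma rests on the principle that a functional of small rank, killed by the Jacobian ideal, is concentrated on a curve of small degree. Over $\CC$, and for rank linear in $n$, this principle underlies the work of Green, Voisin and Otwinowska on large components of the Noether--Lefschetz locus \cite{Gr,Vo,Ot}.

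\begin{lem}\label{lem:rank}
With probability $1-o(1)$, either $f$ is not $s$-mild, or the following holds. Every $\xi\in H^2(Y,\Oo(-n))\setminus\Loc_{K+s}$ with $\partial_if\cdot\xi\in\Loc_K$ for all $i$ satisfies
\[
\dim S_{n+u}\xi\ge n^{1.7}.
\]
\end{lem}
\begin{proof}
Suppose that $f$ is $s$-mild and that $\xi$ is a counterexample. Put $T=\lfloor n^{0.9}\rfloor$ and $J=(f,\partial_0f,\dotsc,\partial_3f)\subset S$. Let $\fa_j$ be the ideal of forms vanishing to order $j$ on $\Sigma$. For bounded $j$ it is generated in bounded degree, and $\fa_K\fa_s$ agrees with $\fa_{K+s}$ in large degree. By (L2), $\xi$ is killed by $\fa_KJ$ but not by $\fa_{K+s}$. So some multiple $\xi_0$ of $\xi$ by a form of bounded degree is killed by $J$ but not by $\fa_s$.

The ratio $\dim S_t\xi/\dim S_t$ is non-increasing in $t$. To see this, pass to the standard monomials of the annihilator of $\xi$, which are closed under division. Deleting a variable from a uniform monomial of degree $t+1$, with probability proportional to its exponent, gives a uniform monomial of degree $t$, and monotonicity follows. Also $\dim S_t\xi=\dim S_{2n-4-t}\xi$, as both are the rank of the same pairing. Therefore
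\begin{equation}\label{eq:hilb}
\dim S_t\xi\le8n^{1.7}\qquad(t\le T).
\end{equation}

\emph{Step 1: an ideal that is prime in low degree.} Work in the module of all functionals modulo those killed by $\fa_s$. Suppose that forms $A,B$ of degree $\le T$ satisfy $AB\xi_0=0$ there, while $A\xi_0$ and $B\xi_0$ are nonzero. Then $\dim SA\xi_0+\dim SB\xi_0\le\dim S\xi_0$. So replacing $\xi_0$ by one of these two multiples at least halves $\dim S\xi_0$. This can happen only $C\log n$ times. We arrive at a multiple $\xi_1$ of $\xi_0$, defined on forms of degree at least $2n-CT\log n$, such that the ideal
\[
I=\{A:\ \fa_sA\xi_1=0\}
\]
is proper and has the following property. If $AB\in I$, with $A,B$ forms of degree $\le T$, then $A\in I$ or $B\in I$. By \eqref{eq:hilb}, $I_t$ has codimension at most $8n^{1.7}$ in $S_t$ for $t\le T$.

\emph{Step 2: finding a curve.} Suppose that $I_T$ has a finite base locus. Then $\fa_sI$ contains a regular sequence of three forms of degree at most $T+C$. They kill $\xi_1$ and define a finite scheme $\Delta$. In degrees $t\ge3(T+C)$, the quotient of $S$ by these forms is $H^0(\Oo_\Delta(t))$. So $\xi_1$ is a functional on $\Oo_\Delta$. Its degree exceeds $n+3(T+C)$, so it kills the whole ideal $J\Oo_\Delta$. This ideal contains $\fa_s\Oo_\Delta$, which contradicts $1\notin I$.

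Hence there is an integral curve $\Gamma$ with $I_t\subset I_\Gamma$ for all $t\le T$. Let $D$ be its degree. The equations of cones with a given vertex form a polynomial ring in three variables. By the codimension bound, $I$ contains a nonzero such equation of degree at most $5n^{0.85}$. By Step 1 it contains an irreducible one. If the vertex is not on $\Gamma$, this must be the equation of the cone over $\Gamma$.

Fix a smooth point of $\Gamma$. A general vertex avoids all secant and tangent lines through it, so the projection is birational and the cone is smooth at that point. Thus $D\le5n^{0.85}$, and two general vertices give $G_1,G_2\in I$ of degree $D$ that meet transversally at the generic point of $\Gamma$. Write $G_1=G_1(y_0,y_1,y_2)$, with linear forms $y_i$ chosen so that $G_1$ is monic in $y_2$. Let $\widetilde\Gamma$ be the normalization of $\Gamma$.

We choose three forms outside $I_\Gamma$.
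\begin{itemize}
\item A form $Q\in\fa_s$ of bounded degree.
\item A form $B_1$ of degree $2D-2$ with $B_1I_\Gamma\subset(G_1,G_2)$. By liaison \cite{PS}, the forms with this property, modulo $(G_1,G_2)$, are the sections of $\omega_\Gamma(2)$. There is a nonzero section by Riemann--Roch. It is nonzero at the generic point of $\Gamma$, where $(G_1,G_2)$ is reduced, so $B_1\notin I_\Gamma$.
\item A nonzero partial derivative $B_2$ of $G_1(y)$. It lies in the conductor, so multiplication by $B_2$ sends $\bigoplus_tH^0(\widetilde\Gamma,\Oo(t))$ into $k[y]/(G_1)$.
\end{itemize}
The functional $\xi_2=QB_1\xi_1$ is killed by $I_\Gamma$ and by $J$. So $\psi(a)=\xi_2(B_2a)$ defines a functional on $H^0(\widetilde\Gamma,\Oo(\tau))$, where $2n-CT\log n\le\tau\le2n$. It kills $J_n\cdot H^0(\widetilde\Gamma,\Oo(\tau-n))$. Write $J\Oo_{\widetilde\Gamma}=\Oo(-\fb)$. The form $Q^2B_1B_2$ has degree at most $T$ and is not in $I_\Gamma$, so it is not in $I$. Hence $\psi$ is nonzero on some multiple of $Q$. In particular it is nonzero on $H^0(\Oo(\tau)(-\fb))$.

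\emph{Step 3: a differential equation for $f$.} The operators $1$ and $x_i\partial_j$ span, at each point, the dual of the four-dimensional space of $1$-jets of $\Oo(n)$. Take three general linear combinations $\Dd_1,\Dd_2,\Dd_3$ of them. They are independent at the generic point of $\Gamma$, and the forms $\Dd_if\in J_n$ give an exact sequence on $\widetilde\Gamma$,
\[
0\to\Kk\to\Oo(-n)^3\to\Oo(-\fb)\to0 .
\]
The existence of $\psi$ shows that $H^1(\Kk(\tau))\ne0$. As $\Kk$ has rank two, $\Kk^\vee=\Kk(3n)(-\fb)$. Also $\omega_{\widetilde\Gamma}$ embeds in $\Oo(D)$. By Serre duality, $\Kk(3n-\tau+D)$ has a nonzero section. Multiplying it by $B_2$, we get forms $a_1,a_2,a_3\in k[y]$ of a common degree at most $CT\log n$, not all zero on $\Gamma$, such that
\begin{equation}\label{eq:ode}
\Dd f=0\ \textrm{ on }\Gamma,\qquad\Dd=a_1\Dd_1+a_2\Dd_2+a_3\Dd_3 .
\end{equation}
We may take the $a_i$ of degree less than $D$ in $y_2$.

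\emph{Step 4: this is unlikely.} We regard \eqref{eq:ode} as a linear system for $f \bmod p$, and first bound its rank. Let $n_0\in\{1,\dotsc,p\}$ be congruent to $n$ modulo $p$. Forms of degree $n_0$ generate all $1$-jets and satisfy the same Euler relation as forms of degree $n$. So $\Dd f_*\notin I_\Gamma$ for some $f_*\in S_{n_0}$. Since $\Dd(f_*A^p)=A^p\,\Dd f_*$, the rank is at least the dimension of $k[y]/(G_1)$ in degree $(n-n_0)/p$. This is at least $cDn$.

Next we count parameters. On $\Gamma$ write $B_2x_j=P_j(y)$, with $P_j$ of degree $D$. Then \eqref{eq:ode} says that
\[
\sum_ia_i(y)\,(\Dd_if)(P_0(y),\dotsc,P_3(y))
\]
has remainder zero on division by $G_1$. The coefficients of the remainder are linear in $f$. They have degree at most $Cn^2$ in the coefficients of $G_1$, $P_j$, $\Dd_i$ and $a_i$, and there are at most $CDT\log n$ of these. Apply Lemma \ref{lem:param}, and sum over $D$ and over the degree of the $a_i$. The total probability is at most
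\[
n\sum_{D\ge1}\exp\big(CDT\log^2n-cDn\big)=o(1).\qedhere
\]
\end{proof}

It remains to use the randomness of $g$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The event that no coordinate point is singular has probability $(1-\mu(0)^4)^4>0$. So by Lemma \ref{lem:mild} it suffices to show, for fixed $s$, that
\[
\prob(f\textrm{ is $s$-mild and }\Pic(X)\ne\ZZ h)\to0 .
\]

Let $\Aa$ be the set of monomials whose coefficient is congruent modulo $p$ to the atom $a$ of \eqref{eq:hyp}. All but $Cu^3$ of the monomials of degree $n+u$ have every exponent at most $n$. Each of these has at least $u+1$ divisors of degree $n$. With probability $1-o(1)$, each of them has a divisor in $\Aa$. In that case every $\xi$ satisfies
\begin{equation}\label{eq:sparse}
\dim S_{n+u}\xi\le Cu^3\big(1+\dim\operatorname{span}\{x^\alpha\xi:x^\alpha\in\Aa\}\big).
\end{equation}
This event and the conclusions of Lemmas \ref{lem:mult} and \ref{lem:rank} depend only on $f\bmod p$. Condition on a reduction that has an $s$-mild lift and for which all three hold. Condition also on the coefficients outside $\Aa$. By \eqref{eq:hyp}, the remaining coefficients of $g\bmod p$ are independent, with atoms at most some $\kappa'<1$.

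Extend $\ob$ to a $k$-linear map on $\Pi\otimes k$. For each $m$ and each eigenspace of $\sigma$ on $\Pi_m\otimes k$, let $E\subset\mathbf H$ be the full preimage of its image in $\mathbf H/\Loc_K$. By Lemma \ref{lem:mult} there are at most $Cn^3$ such spaces $E$, each of dimension at most $n^{1.65}+C$. They are determined by $f\bmod p$.

Suppose that $f$ is $s$-mild and $\Pic(X)\ne\ZZ h$. Take a simple $\FF_p[\sigma]$-submodule $\Theta$ of the subspace given by Lemma \ref{lem:spec}. For $0\ne M\in\Theta$ we have $\eta-g\xi\in\Loc_K$. By Lemma \ref{lem:inj}, applied with $K+s$, we also have $(\eta,\xi)\notin\Loc_{K+s}$. So $\xi\notin\Loc_{K+s}$. Since $\Theta$ is simple, $\Theta\otimes k$ is spanned by eigenvectors, and one of them also has $\xi\notin\Loc_{K+s}$. After adjusting $\eta$ by an element of $\Loc_K$, we find that some $E$ contains a pair $(\eta,\xi)$ with
\[
g\xi=\eta,\qquad\xi\notin\Loc_{K+s}.
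\]
By Lemma \ref{lem:inj}, this $\xi$ satisfies $\partial_if\cdot\xi\in\Loc_K$. So by Lemma \ref{lem:rank} and \eqref{eq:sparse}, the system $g\xi=\eta$ has rank at least $cn^{1.7}/\log^6n$ in the coefficients of $g$ that are still random. Apply Lemma \ref{lem:param} with parameter space $E$ and $\Delta=1$. The conditional probability is at most
\[
Cn^3\exp\Big(Cn^{1.65}\log n-\frac{cn^{1.7}}{\log^6n}\Big),
\]
which tends to $0$.
\end{proof}

\end{document}
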